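\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\MM}{\mathcal{M}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}[1]{\widetilde{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sech}{sech}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

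\title[Sharp long-time bounds for Ricci flow]{Sharp long-time curvature bounds for 3~dimensional Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the optimal constants in the long-time curvature estimate for Ricci flow with surgery on closed $3$-manifolds. For every initial metric, $t\sec$ lies asymptotically in $[-\frac12,\frac14]$ and $t\Ric$ in $[-\frac34,\frac16]$. This follows from a classification of blowdown limits: all of them belong to an explicit list of expanding solitons. The sectional curvature bounds were proposed by Bamler, while the lower Ricci bound that he proposed turns out to be false. We also disprove the expected diameter bound $C\sqrt t$ for geometric manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper describes the local geometry of a $3$ dimensional Ricci flow at large times. Informally, we prove the following.

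\begin{quote}
\textit{At scale $\sqrt t$, the universal cover of a long-time existent Ricci flow on a closed $3$-manifold is eventually close, near every point, to an expanding soliton from an explicit list. In particular $|{\sec}|\le(\frac12+o(1))t^{-1}$, regardless of the topology and the initial metric.}
\end{quote}

Building on work of Hamilton \cite{Ham}, Perelman \cite{Per2} showed that the noncollapsed part of a Ricci flow with surgery becomes hyperbolic. Bamler \cite{Bam1} proved that surgeries stop and that $|{\Rm}|<Ct^{-1}$ for large $t$ if all aspherical pieces of the manifold are hyperbolic. In \cite{Bam2} he removed this condition. His constant $C$ is not explicit, and he asked \cite[Question 1.9]{Bam2} whether asymptotically
\[ -\tfrac12\le t\sec\le\tfrac14\qquad\text{and}\qquad-\tfrac12\le t\Ric\le\tfrac16 . \]

Under the additional assumption $\diam_tM\le C\sqrt t$, Lott \cite{Lot1} proved convergence of the universal cover to a homogeneous expanding soliton. This assumption forces $M$ to be geometric. Whether it holds on all geometric manifolds was asked in \cite{Lot1} and \cite[Question 1.7]{Bam2}. Lott \cite{Lot2} recently confirmed it for the flat, Nil and Sol types. For the Seifert manifolds with hyperbolic base, Lott and Sesum \cite{LS} identified the limit over the thick part of the base when the metric is a warped product. To our knowledge, the limits in general Seifert pieces and in the regions between geometric pieces had not been determined.

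We make no assumption on topology, diameter or symmetry. The notions concerning surgery are those of \cite{Bam1,Bam2}, and ``sufficiently precise'' refers to the cutoff function of \cite[Theorem 1.1]{Bam2}.

\begin{Theorem}\label{Thm:main}
Let $\MM$ be a Ricci flow with surgery on $[0,\infty)$ with normalized initial conditions and sufficiently precise cutoff. For every $\eps>0$ there is a time after which no surgeries occur and
\[ -\tfrac12-\eps<t\sec<\tfrac14+\eps,\qquad-\tfrac34-\eps<t\Ric<\tfrac16+\eps \]
on all of $\MM(t)$. None of the four constants can be improved.
\end{Theorem}

The statement about surgeries is Bamler's, and we use his results as an input. To describe the solitons, we associate to a map $p:\IR\to\IR^2$ the metric
\begin{equation}\label{eq:metric}
d\sigma^2+e^{2u_1(\sigma)}dx_1^2+e^{2u_2(\sigma)}dx_2^2,\qquad(u_1,u_2)'=p,
\end{equation}
on $\IR^3$. If $p$ is constant and $|p|^2=\frac12$, we call it $\cS_p$. These are well-known homogeneous solitons, which include $\IH^3$, $\IH^2\times\IR$ and Sol. For $0<k\le1$ and an orthonormal basis $e,e^\perp$ of $\IR^2$, let $\BB_{k,e}$ be the metric given by
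\begin{equation}\label{eq:soliton}
\sqrt2\,p=\tanh\Big(\frac{k\sigma}{\sqrt2}\Big)e+\sqrt{1-k^2}\,\sech\Big(\frac{k\sigma}{\sqrt2}\Big)e^\perp .
\end{equation}
We have not found this family in the literature. A different soliton of the form \eqref{eq:metric}, with a cusp end and a flat end, is due to Ramos \cite{Ram}.

Let $\td M$ be the universal cover of $M$. By a \emph{blowdown limit} we mean the universal cover of a smooth pointed limit of the flows $(\td M,t_i^{-1}g(t_it),x_i)$, $t\in(0,\infty)$, where $t_i\to\infty$ and the points $x_i$ are arbitrary.

\begin{Theorem}\label{Thm:limits}
Let $g(t)$, $t\in[0,\infty)$, be a Ricci flow on a closed $3$-manifold. Every sequence $(x_i,t_i)$ with $t_i\to\infty$ has a subsequence with a blowdown limit, and every blowdown limit is an expanding soliton. It is flat, or the Nil soliton, or some $\cS_p$, or some $\BB_{k,e}$ with $e=(1,0)$ or $e=\frac1{\sqrt2}(1,1)$.
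\end{Theorem}

Our last result gives negative answers to two of the questions above. Part (a) already applies to the manifolds considered in \cite{Bam1}.

\begin{Theorem}\label{Thm:examples}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $g(t)$ be as in Theorem \ref{Thm:limits}, with $M$ orientable. Suppose that a torus of the geometric decomposition has hyperbolic pieces on both sides. Let $D$ be the distance between the two cusp shapes in the Teichm\"uller space of this torus, normalized to have curvature $-1$, and put $k=(1+\frac{D^2}{2\pi^2})^{-1/2}$. Then $\BB_{k,e}$ with $e=\frac1{\sqrt2}(1,1)$ is a blowdown limit, and
\[ \limsup_{t\to\infty}\,t\min\Ric\le-\tfrac34+\tfrac12\big(k-\tfrac1{\sqrt2}\big)^2<-\tfrac12 . \]
\item On the product of a genus $2$ surface and a circle there is a long-time existent Ricci flow with $\diam_t\ge c\sqrt t\log t$ for some $c>0$ and all large $t$.
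\end{enumerate}
\end{Theorem}

Here is an outline of the proof. A collapsed blowdown limit has one or two Killing fields. In the first case its quotient has finite area, and an entropy argument shows that the limit is $\IH^2\times\IR$. In the second case the metrics on the orbits trace out a curve, which moves by an equation resembling curve shortening. If this curve is planar and convex, a Harnack inequality shows that it is a line or a translating curve similar to the grim reaper. These are $\cS_p$ and $\BB_{k,e}$. To obtain planarity and convexity, we follow the whole neck around the base point backwards in time. The error in its symmetry is bounded by the size of its cross-section, and this size is controlled by a strict subsolution of the heat equation. So the errors do not accumulate. The neck forgets its initial geometry and inherits convexity from its two ends.

Section \ref{sec:limits} collects the known long-time results, and section \ref{sec:circle} treats collapse along circles. Sections \ref{sec:invariant} and \ref{sec:convex} concern flows with two Killing fields. Necks are introduced in section \ref{sec:necks} and analyzed in section \ref{sec:further}. The three theorems are proved in section \ref{sec:proofs}.

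\section{Known long-time results and blowdown limits}\label{sec:limits}
Let $g(t)$, $t\in[0,\infty)$, be a Ricci flow on a closed, connected, orientable $3$-manifold $M$. We write $\tau=\log t$ and $\hat g=t^{-1}g$.

\begin{Proposition}[{\cite[Theorem 1.1]{Lot2}}]\label{Prop:Lott}
If $M$ is of flat, Nil or Sol type, then $(M,\hat g)$ has bounded diameter as $t\to\infty$, and the lifted blowdown flows converge to the flat, Nil or Sol soliton respectively.
\end{Proposition}

\emph{Until the end of section \ref{sec:further} we assume that $M$ is not of one of these three types.}

\begin{Proposition}[{\cite[Corollary 1.2, Theorem 1.4]{Bam2}}]\label{Prop:Bamler}
$M$ is aspherical and $|{\Rm}|\le Ct^{-1}$. There is an $A_0<\infty$ such that for every $\mu>0$ and all large $t$, incompressible tori cut $(M,\hat g)$ into pieces of three kinds.
\begin{enumerate}[label=(\roman*)]
\item Hyperbolic pieces. As $t\to\infty$, they converge smoothly to the hyperbolic components $H_j$ of the geometric decomposition, with curvature $-\frac14$.
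\item Seifert pieces, whose fibers have diameter $o(1)$. The projections are Riemannian submersions for a metric that is $(1+\mu)$-bilipschitz to $\hat g$. The bases have total area at most $A_0$, and each has area at least $c(\mu)>0$. The diameters of the pieces, the geodesic curvature of the fibers and the curvature of the bases are bounded by $C(\mu)$.
\item Torus pieces, which are interval bundles over a torus or Klein bottle. Their generic cross-sections are incompressible tori of diameter less than $\mu$. If a component of the complement of the hyperbolic pieces is diffeomorphic to $T^2\times I$, then it is a torus piece.
\end{enumerate}
\end{Proposition}

By Shi's estimates, all derivatives of the curvature of $\hat g$ are bounded. Given $x_i$ and $t_i\to\infty$, pass to a subsequence such that $(M,\hat g(t_i),x_i)$ has a Gromov--Hausdorff limit $Z$. Its dimension $d$ is positive, because $M$ is not almost flat.

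We use the following facts about collapse with bounded curvature (\cite{Fuk}, \cite{CFG}; see \cite{Lot1} for the setting of flows). If $d=2$, then $Z$ is an orbifold, and over compact subsets of $Z$ the manifold is Seifert fibered. If $d=1$, the manifold is fibered by tori over compact subsets of the interior of $Z$, and an endpoint of $Z$ corresponds to a solid torus or a twisted interval bundle over the Klein bottle. Near a regular fiber, the fibers have diameter $o(1)$ and bounded second fundamental form, and the universal cover of a fibered neighborhood is noncollapsed. Its deck groups converge to an isometric action of $\IR^{3-d}$. The resulting Killing fields are independent of time, and a nontrivial one can vanish only on the core of a solid torus over an endpoint.

\begin{Lemma}\label{Lem:limits}
The regular fibers are $\pi_1$-injective in $M$. The injectivity radius of $(\td M,\hat g)$ is bounded from below for large $t$, so blowdown limits exist along subsequences. Moreover:
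\begin{enumerate}[label=(\alph*)]
\item If $d=3$, then $Z$ is one of the $H_j$ and the blowdown limit is $\IH^3$.
\item If $d\le2$, the Killing fields above satisfy $|\nabla X|\le Ct^{-1/2}|X|$, with $C$ independent of the limit.
\item If $d=2$, the quotient metric $h(t)$ on $Z$ has area at most $A_0t$ for all $t>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix a compact subset of $Z$, then a small $\mu$, and then a large $i$. If $d=3$, there are no short essential loops over this subset, so we are in a hyperbolic piece. If $d=2$, short loops generate cyclic groups. So we are neither in a torus piece nor deep in a cusp, and hence in a Seifert piece. Its fibers are short and have infinite order, which proves injectivity. The area bound in (ii), applied at the times $t_it$, gives (c).

Let $d=1$, and suppose that a Seifert piece stays at bounded distance. Its regular fibers are essential loops of bounded geodesic curvature, so their length is at least a constant times the systole of a nearby torus fiber. By (ii) the same holds for the volume of the piece. This is impossible, since balls of bounded radius have volume $o(1)$ times this systole. So points over the interior of $Z$ lie in torus pieces or deep in cusps. A fibered neighborhood $T^2\times I$ therefore contains an incompressible torus and is itself $\pi_1$-injective. In particular there are no solid tori over endpoints.

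It follows that $\td M$ is noncollapsed near regular fibers, and hence near $x_i$ by the curvature bound. If (b) failed, a diagonal sequence would give a limit in which one of the Killing fields satisfies $X=0$ and $|\nabla X|=1$ at some point. We have just excluded this.
\end{proof}

\section{Collapse along circles}\label{sec:circle}
\begin{Proposition}\label{Prop:circle}
If $d=2$, the blowdown limit is $\IH^2\times\IR$. The first factor has curvature $-\frac1{2t}$, and the Killing field is tangent to the second factor.
\end{Proposition}

We will use Lott's version \cite{Lot1} of the expanding entropy of \cite{FIN}, and the energy estimate of \cite[Lemma 2.1]{LS}.

\begin{proof}
Locally the limit has the form $h+e^{2u}(d\theta+\omega)^2$. Put $f=e^u{*d\omega}$, let $K$ be the curvature of $h$, and let $S=2K-|\nabla u|^2-\frac12f^2$. By Lemma \ref{Lem:limits}(b), $du$, $f^2$, $K$ and their derivatives satisfy scale-invariant bounds. Since $Z$ is complete and has finite area, we may integrate by parts whenever the terms involved are bounded. After pulling back by the flow of $-\nabla u$, the Ricci flow equation gives
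\begin{equation}\label{eq:circle}
\partial_th=(f^2-2K)h+2\,du\otimes du,\qquad\partial_tu=\Delta u-\tfrac12f^2 .
\end{equation}
The variation of $K\,dA$ is a divergence, so $A_*=-2\int K\,dA$ is constant. The quantities $A=t^{-1}\area Z$, $I=\int|\nabla u|^2dA$ and $J=\int f^2dA$ are bounded, and
\begin{equation}\label{eq:AI}
\begin{aligned}
\partial_\tau A&=A_*-A+I+J,\\
\partial_\tau I&=-t\int\big(|\nabla u|^4+2(\Delta u)^2-f^2\Delta u\big)dA\le-A_0^{-1}I^2+CJ .
\end{aligned}
\end{equation}

For probability densities $\rho$ on $Z$ such that $\log\rho$ and its derivatives are bounded, set
\[ \FF=\int(S+|\nabla\log\rho|^2)\rho\,dA,\qquad\WW=t\FF+\int\rho\log(t\rho)\,dA . \]
Then $\FF$ is Perelman's energy \cite{Per1} for the potential $\phi=u-\log\rho$, taken per unit length of the fiber. If $\rho$ solves the conjugate heat equation $-\partial_t\rho=\Delta\rho-(S-\frac12f^2)\rho$, his computation gives $\partial_t\FF=2\int|T|^2\rho\,dA$, where $T=\Ric+\nabla^2\phi$ is formed in three dimensions. We also have $\FF=\int(\tr T)\rho\,dA$ and
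\[ \partial_t\int\rho\log\rho\,dA=\FF-\frac12\int f^2\rho\,dA=\int\ip Th\rho\,dA . \]
Therefore
\begin{equation}\label{eq:W}
\partial_\tau\WW=2\int\big|tT+\tfrac12h\big|^2\rho\,dA+\frac t2\int f^2\rho\,dA .
\end{equation}

Let $\WW_*(\tau)$ be the infimum of $\WW$; it is continuous in $\tau$. As $|tS|\le C$, the equation
\[ -4t\Delta w+tSw+w\log(tw^2)=0 \]
has the constant sub- and supersolutions $tw^2=e^{\mp C}$. So it has a solution between them, whose derivatives are bounded by interior estimates on the blowdown limit. The density $\rho=w^2/\int w^2dA$ is a critical point of the convex functional $\WW$, hence a minimizer, and $t\rho\ge c>0$. Evolving it backwards, we see that the lower left derivative of $\WW_*$ is at least the right side of \eqref{eq:W}, which is at least $cJ$.

Jensen's inequality gives
\begin{equation}\label{eq:Jensen}
\WW\ge t\FF-\log A\ge-C .
\end{equation}
So $\WW_*$ is nondecreasing and bounded from below, and $J$ is integrable near $\tau=-\infty$. By \eqref{eq:AI}, so is $I^2$, and then $A\to A_*$ as $\tau\to-\infty$. Along some sequence $\tau\to-\infty$, the right side of \eqref{eq:W} at the minimizer tends to $0$, which implies $t\FF\to-1$. Now \eqref{eq:Jensen} shows that $A_*>0$ and that $\WW_*\ge-1-\log A_*$ at all times. On the other hand, the constant density gives
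\[ \WW_*\le-\frac{A_*+I+J/2}{A}-\log A\le-1-\log(A_*+I+J/2). \]
Thus $I=J=0$, $A=A_*$, and the constant density is a minimizer. So $S=2K$ is constant in space, and it equals $-t^{-1}$.
\end{proof}

\section{Ricci flows with two Killing fields}\label{sec:invariant}
If $d=1$, the blowdown limit has the form $t\,d\sigma^2+G$ on $\IR\times\IR^2$. Here $d\sigma$ is a complete, time-dependent line element on $\IR$, and $G$ is an inner product on $\IR^2$ depending on the point of $\IR$ and on time. A prime denotes $\partial_\sigma$. Put
\[ p=\tfrac12G^{-1}G',\qquad q=p',\qquad\eta=\tfrac12-|p|^2, \]
where $|p|^2=\tr p^2$. By Lemma \ref{Lem:limits}(b) and the curvature bounds, $p$ and each of its derivatives are uniformly bounded. We call any Ricci flow on $(0,\infty)$ with these properties an \emph{invariant flow}. Along any sequence of base points and base times $\tau_i$, an invariant flow subconverges to another one, which we call a \emph{limit} of it.

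Let $n$ be the unit normal of the orbits. The curvature operator of $\hat g$ is $-(q+p^2)$ on the planes containing $n$ and $-\det p$ on the plane tangent to the orbit. There are no mixed terms. After pulling back by the flow of $-(\tr p)\partial_\sigma$, the Ricci flow equation becomes (compare \cite[section 3]{LS})
\begin{equation}\label{eq:reduced}
\tfrac12G^{-1}\partial_\tau G=q,\qquad\partial_\tau\,d\sigma=-\eta\,d\sigma,
\end{equation}
and on invariant functions the heat operator $\Box=\partial_\tau-\Delta_{\hat g}$ becomes $\partial_\tau-\partial_\sigma^2$. Since $[\partial_\tau,\partial_\sigma]=\eta\partial_\sigma$, we get $\Box p=2[p,q]+\eta p$. For $0\ne X\in\IR^2$ and $v=X/|X|_G$ we find
\begin{equation}\label{eq:basic}
\begin{gathered}
\Box\eta=2|q|^2-\eta+2\eta^2,\qquad\Box\log\det G=0,\\
\Box\log|X|_G=-2\big(|pv|^2-\ip{pv}v^2\big)\le0 .
\end{gathered}
\end{equation}

We call the flow \emph{diagonal} if $G=e^{2u_1}dx_1^2+e^{2u_2}dx_2^2$. We then regard $u$, $p=u'$ and $q$ as vectors in $\IR^2$. They satisfy
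\begin{equation}\label{eq:diag}
\Box u=0,\qquad\Box p=\eta p,\qquad\Box q=2\eta q-2\ip pq\,p .
\end{equation}

\begin{Lemma}\label{Lem:Harnack}
In a diagonal invariant flow we have, for every $b\in\IR^2$,
\begin{equation}\label{eq:Harnack}
H_b:=\eta-2\ip qb+\tfrac12|b|^2-\ip pb^2\ge0 .
\end{equation}
Either $\eta\equiv0$ and the flow is some $\cS_p$, or $\eta>0$ everywhere. In the second case $z=\sqrt\eta$ satisfies
\begin{equation}\label{eq:z}
\Box z=\eta z-\DD,\qquad\DD:=z^{-1}\big(\tfrac12z^2-|q|^2-(z')^2\big)\ge0 .
\end{equation}
If $\DD$ vanishes at some point, then that time slice is some $\BB_{k,e}$. If $\DD\equiv0$, then the flow is the corresponding expanding soliton.
\end{Lemma}

Up to a constant, $H_b$ is Perelman's weighted scalar curvature for a weight that solves the heat equation; compare \cite{Str}. The cases $b=0$ and $b=(1,0)$ are estimates from \cite{Lis} and \cite{LS}.

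\begin{proof}
Expanding both sides using \eqref{eq:basic} and \eqref{eq:diag} gives
\begin{equation}\label{eq:Hevol}
\Box H_b=-H_b+2\big(\eta-\ip qb\big)^2+2\big|q+\ip pb\,p-\tfrac12b\big|^2 .
\end{equation}
As $H_b$ is bounded, the maximum principle yields $H_b\ge-Ce^{\tau_0-\tau}$ for every $\tau_0<\tau$. This proves \eqref{eq:Harnack}. The choice $b=2q$ gives $2|q|^2\le\eta$, so $-\eta\le\Box\eta\le2\eta^2$. If $\eta$ has a zero, it therefore vanishes at all earlier times by the strong maximum principle, and at all later times by the weak one. Then $q=0$ and $p$ is constant.

Suppose that $\eta>0$. The equation in \eqref{eq:z} follows from \eqref{eq:basic}. Minimizing the quadratic polynomial $H_b$ gives
\[ \min_bH_b=\eta-2|q|^2-2\eta^{-1}\ip pq^2=2z\DD , \]
so $\DD\ge0$. If $\DD$ has a zero, then so does some $H_b$. By \eqref{eq:Hevol}, up to that time we have
\begin{equation}\label{eq:solitoneq}
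q=\tfrac12b-\ip pb\,p,\qquad\eta=\ip qb .
\end{equation}
Write $b=ke$ with $k>0$, $|e|=1$, and let $x=\ip pe$. Then $x^2<\frac12$, $x'=k(\frac12-x^2)$ and $\eta=kx'$. Hence $\ip p{e^\perp}^2=(1-k^2)(\frac12-x^2)$, and integration gives \eqref{eq:soliton}. By \eqref{eq:reduced} and \eqref{eq:solitoneq}, $\hat g$ evolves by the flow of $-\ip pb\partial_\sigma$ and by dilations of $x_1,x_2$. So it is a soliton.
\end{proof}

\section{Classification of convex flows}\label{sec:convex}
The \emph{defect} of a function $w$ on an ordered set is the supremum of $w(\sigma_2)-\max\{w(\sigma_1),w(\sigma_3)\}$ over all $\sigma_1\le\sigma_2\le\sigma_3$. Functions of defect $0$ are called \emph{quasiconvex}.

\begin{Definition}\label{Def:convex}
A diagonal invariant flow is \emph{convex with axis} $e$, where $|e|=1$, if there is an $L<\infty$ such that at every time
\begin{enumerate}[label=(\roman*)]
\item $\ip u\nu$ is quasiconvex for all $\nu\in\IR^2$ with $\ip\nu e\ge0$, and
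\item the integral of $|p|$ over every interval of length $L$ is at least $1$.
\end{enumerate}
\end{Definition}

Both properties pass to limits.

\begin{Proposition}\label{Prop:convex}
A convex flow with axis $e$ is one of the solitons $\cS_p$ or $\BB_{k,e}$.
\end{Proposition}

\begin{proof}
Let $y=\ip p{e^\perp}$. By (i) with $\nu=\pm e^\perp$, it does not change sign on any time slice. By the maximum principle, we can choose $e^\perp$ such that $y\ge0$ at all times. Where $p\ne0$, write
\[ p=|p|(\sin\theta\,e+\cos\theta\,e^\perp),\qquad|\theta|\le\tfrac\pi2 . \]
Property (i) says that $\theta$ is nondecreasing in $\sigma$. We extend it monotonically over the zeros of $p$ and obtain measures $d\theta_\tau$ of mass at most $\pi$. By (ii), $|u|\to\infty$ at both ends, with asymptotic directions determined by $\theta(\pm\infty)$. Since $\partial_\tau u$ is bounded, $\theta(\pm\infty)$ is independent of time.

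\medskip\noindent\emph{Step 1. If the mass is less than $\pi$, then $\eta\equiv0$.}
In this case some component $w=\ip p\nu$ satisfies $w\ge c|p|$. We have $\inf w>0$. Otherwise $w$ would have a zero in some limit, and the strong maximum principle would contradict (ii). If $\eta>0$, pass to a limit in which $z/w$ attains its positive supremum $\lambda$. At the maximum point $0\le\Box(z-\lambda w)=-\DD$. So this slice is given by \eqref{eq:soliton}, and $p(-\infty)=-p(\infty)$. This contradicts $\inf w>0$.

From now on assume $\eta>0$. Then the mass is $\pi$, and distances decrease in time.

\medskip\noindent\emph{Step 2. For every measurable $E\subset\IR$ and every $\tau_0$,}
\begin{equation}\label{eq:tail}
\int_Ez\,d\sigma\Big|_{\tau_0}\le C\int_0^\infty e^{-s/16}\int_\IR\frac{d\theta_{\tau_0-s}}{1+\dist_{\tau_0}(\cdot,E)}\,ds .
\end{equation}
Applying Step 1 to limits, we find for each $\eps>0$ an $R_\eps$ such that $\eta(\sigma,\tau)\ge\eps$ implies $d\theta_\tau(B_\tau(\sigma,R_\eps))>3$. Two such balls must meet. So for every interval $I$
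\begin{equation}\label{eq:inteta}
\int_I\eta\,d\sigma\le\eps|I|+R_\eps .
\end{equation}
For a large fixed $R$, put $F(\sigma,\tau)=\int_{\tau-1}^\tau d\theta_s(B_s(\sigma,R))\,ds$. We claim that
\begin{equation}\label{eq:source}
\Box\eta\le-\tfrac12\eta+CF^2 .
\end{equation}
If $\eta\ge\frac18$ somewhere in $B_\tau(\sigma,1)\times[\tau-1,\tau]$, then $\eta\ge\frac1{16}$ there for a definite time, so $F\ge c$ and the claim is clear. Otherwise $|p|$ is bounded from below on this set. Differentiating $\Box\theta=2(\log|p|)'\theta'$ gives a linear parabolic equation for $\theta'\ge0$ with bounded coefficients, so $\theta'\le CF$ by interior estimates. Moreover, $\DD\ge0$ implies $(|p|')^2\le\eta^2$. Thus \eqref{eq:basic} gives $\Box\eta\le(\theta')^2-\eta+4\eta^2$, and \eqref{eq:source} follows.

Fix $\sigma_0$ and consider, for $\tau\le\tau_0$, the proper function
\[ \Phi=e^{(\tau_0-\tau)/8}\big(1+\ell^{-2}\dist_\tau(\sigma_0,\cdot)^2\big)^2 . \]
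By \eqref{eq:inteta} we have $\Box\Phi\ge-(\frac18+4\eps+2R_\eps\ell^{-1}+12\ell^{-2})\Phi\ge-\frac14\Phi$, if we choose $\eps$ small and then $\ell$ large. So at a maximum point of $\eta/\Phi$, inequality \eqref{eq:source} gives $\eta\le4CF^2$. Hence
\[ z(\sigma_0,\tau_0)\le C\sup\frac F{\sqrt\Phi}\le C\int_0^\infty e^{-s/16}\int_\IR\frac{d\theta_{\tau_0-s}}{1+\dist_{\tau_0}(\sigma_0,\cdot)^2}\,ds . \]
Integration over $\sigma_0\in E$ proves \eqref{eq:tail}.

\medskip\noindent\emph{Step 3. A monotone quantity.}
By Step 2, $m(\tau)=\int z\,d\sigma$ is bounded. Integrating \eqref{eq:z} against cutoff functions gives $\partial_\tau m=-\int\DD\,d\sigma$. The curve $(p,z)$ joins two antipodal points on the sphere of radius $1/\sqrt2$ in $\IR^3$, and $\DD\ge0$ says that its speed is at most $z/\sqrt2$. So $m\ge\pi$. It remains to show that $m(\tau_i)\to\pi$ for some $\tau_i\to-\infty$, because then $\DD\equiv0$. The axis of the soliton is $e$, since $\theta(\pm\infty)=\pm\frac\pi2$.

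Suppose first that $\sup z(\cdot,\tau_i)\to0$ for some $\tau_i\to-\infty$. Fix $\lambda>0$, and let $E_i=\{z>\lambda y\}$ at time $\tau_i$. In every limit based at points of $E_i$, the vector $p$ is constant and equals $\pm e/\sqrt2$. So for fixed $R$ and $s$, the function $\theta(\cdot,\tau_i-s)$ is continuous and within $o(1)$ of $\pm\frac\pi2$ on the $R$-neighborhood of $E_i$. As $\theta$ is monotone, this neighborhood has measure $o(1)$ with respect to $d\theta_{\tau_i-s}$. By \eqref{eq:tail}, $\int(z-\lambda y)_+d\sigma\to0$ along $\tau_i$. This integral is nonincreasing in time, because $\Box(z-\lambda y)\le\eta(z-\lambda y)$. Hence $z\le\lambda y$ for all $\lambda>0$, which contradicts $z>0$.

So there are points with $z(\sigma_i,\tau_i)\ge c>0$ and $\tau_i\to-\infty$. Since $\DD$ is integrable in space-time, a limit at these points is a soliton \eqref{eq:soliton}. On it, both $z\,d\sigma$ and $d\theta$ have mass $\pi$. Thus for fixed $s$, the mass of $d\theta_{\tau_i-s}$ outside $B_{\tau_i}(\sigma_i,R)$ tends to $0$ as first $i\to\infty$ and then $R\to\infty$. By \eqref{eq:tail}, so does the mass of $z\,d\sigma$ outside $B_{\tau_i}(\sigma_i,2R)$. Therefore $m(\tau_i)\to\pi$.
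\end{proof}

\section{Collapse along tori}\label{sec:necks}
We return to the flow on $\td M$. Distances refer to $\hat g$, and $\Box=\partial_\tau-\Delta_{\hat g}$. Given $(x,\tau)$ and a deck transformation $\gamma$, let $\|\gamma\|$ be its largest displacement on $B(x,1)$. Let $\delta_0(x,\tau)$ be the least $r$ for which the elements with $\|\gamma\|\le r$ generate a non-cyclic group. By section \ref{sec:limits}, $\delta_0\to0$ along a convergent sequence if and only if $d=1$. Hence, at late times and on the set $U$ where $\delta_0$ is less than a small constant, the short elements generate a locally constant group $\Gamma\cong\IZ^2$. It is the fundamental group of the torus fiber.

\begin{Lemma}\label{Lem:symmetry}
There is a smooth field $G$ of inner products on $\Gamma\otimes\IR$ over $U$, equivariant under deck transformations, with the following property. On a parabolic neighborhood of fixed size around each point, the pair $(g,G)$ agrees, up to relative errors $O(\delta_0)$ in each $C^m$, with a family of metrics invariant under a locally free action of $\Gamma\otimes\IR$ and the inner product of its Killing fields. For short $\gamma$, the norm $t^{-1/2}|\gamma|_G$ is comparable to $\|\gamma\|$.
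\end{Lemma}

\begin{proof}
Choose a shortest basis $\gamma_1,\gamma_2$ of $\Gamma$, with norms $r_1\le r_2\le C\delta_0$. Use a time-independent chart of fixed size in which $\hat g$ has bounded derivatives, and write $\gamma_j=\mathrm{id}+\xi_j$. An isometry depends smoothly on its $1$-jet, so $\|\xi_j\|_{C^m}\le C_mr_j$. Put $Y_j=\xi_j/r_j$. Taylor expansion of $\gamma_j^*\hat g=\hat g$ and of $\gamma_1\gamma_2=\gamma_2\gamma_1$ gives
\[ \mathcal L_{Y_j}\hat g=O(\delta_0),\qquad[Y_1,Y_2]=O(\delta_0) \]
in each $C^m$, including time derivatives.

The fields $Y_1,Y_2$ are uniformly independent. Otherwise, by Lemma \ref{Lem:limits}(b), they would converge to the same Killing field up to sign along some sequence with $\delta_0\to0$. If $n$ is the integer nearest to $r_2/r_1$, one of the elements $\gamma_2\gamma_1^{\pm n}$ would then have norm at most $\frac12r_1+o(r_2)<r_2$.

The flows of $Y_1,Y_2$, applied to a transverse curve, therefore define coordinates $(s,x_1,x_2)$ in which $\partial_{x_j}=Y_j+O(\delta_0)$ and $\partial_{x_j}\hat g=O(\delta_0)$. Freezing the coefficients at $x_1=x_2=0$ gives the invariant metrics. Locally, set $G(\gamma_j,\gamma_l)=g(\xi_j,\xi_l)$. An element $\gamma=\gamma_1^m\gamma_2^n$ of a shortest basis at a nearby point satisfies $|m|r_1+|n|r_2\le C\|\gamma\|$, since $\Gamma$ acts as a lattice on the lifted fiber. Its displacement field is then $m\xi_1+n\xi_2+O(\delta_0\|\gamma\|)$, and a change of chart causes an error of the same size. So the local definitions agree up to $O(\delta_0)$, and we can glue them by a partition of unity on $M\times\IR$.
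\end{proof}

Put $\hat G=t^{-1}G$. We replace $\delta_0$ by a comparable smooth function $\delta$ of the flat torus $(\Gamma\otimes\IR/\Gamma,\hat G)$. We take it to be homogeneous of degree one in lengths, and equal to area divided by systole whenever this ratio is at least twice the systole. The derivatives of $\log\delta$ are bounded.

Define $\eta=\frac12-\frac14|G^{-1}\nabla G|^2$ and $dm=(\det\hat G)^{-1/2}d{\operatorname{vol}_{\hat g}}$. For an invariant metric, $dm$ is the measure $d\sigma$ on the quotient by $\Gamma$. The invariant metrics of Lemma \ref{Lem:symmetry} solve the Ricci flow equation up to $O(\delta)$ in each $C^m$. So \eqref{eq:basic} and \eqref{eq:reduced} give, for $0\ne X\in\Gamma\otimes\IR$,
\begin{gather}
\Box\log|X|_G\le C\delta,\qquad|\Box\log\det G|\le C\delta,\qquad\Box\eta\ge-\eta-C\delta,\label{eq:approx}\\
\frac d{d\tau}\int\chi\,dm\le\int\big(\Box\chi+(C\delta-\eta)\chi\big)\,dm .\label{eq:measure}
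\end{gather}
In \eqref{eq:measure}, $\chi\ge0$ is a function on a compact, smoothly moving domain in the quotient by $\Gamma$, vanishing to second order on its boundary.

\begin{Lemma}\label{Lem:ends}
For every small $a>0$ there is a $\tau(a)$ with the following property. If $\tau\ge\tau(a)$ and $\frac a{10}\le\delta(x,\tau)\le a$, then one of the following holds on a parabolic neighborhood of size $10$, up to relative errors $O(a)$ in each fixed $C^m$. Here $r$ denotes a signed distance function.
\begin{enumerate}
\item[(H)] $\hat G=e^rG_*$ is independent of time, and $(\Gamma,G_*)$ has the shape of a cusp of some $H_j$.
\item[(S)] $\Gamma$ has an orthogonal basis $\gamma,\varphi$ with $|\varphi|_G\le a|\gamma|_G$. The length $|\varphi|_G$ is constant in space and time. The length $|\gamma|_{\hat G}=\delta$ is independent of time and is a multiple of $e^{r/\sqrt2}$ or of $\cosh(r/\sqrt2)$.
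\end{enumerate}
\end{Lemma}

\begin{proof}
Take a limit along such points with $\tau\to\infty$. It has $d\ge2$. If $d=3$, then $\Gamma$ converges to a cusp group of some $H_j$, which gives (H). If $d=2$, we apply Proposition \ref{Prop:circle}. The shortest element $\varphi$ of $\Gamma$ generates in the limit the translations of the $\IR$-factor. The second basis element $\gamma$ converges to an isometry of $\IH^2$ close to the identity. This isometry is not elliptic, since $|\nabla\log\delta|$ is bounded. The parabolic and hyperbolic cases give the two profiles in (S).
\end{proof}

\begin{Definition}
An \emph{$a$-neck} at a time $\tau\ge\tau(a)$ is the quotient by $\Gamma$ of a component of $\{\delta(\cdot,\tau)\le a\}$ that contains a point with $\delta\le\frac a{10}$.
\end{Definition}

By Lemma \ref{Lem:ends}, we have $|\nabla\log\delta|\ge\frac13$ and $\partial_\tau\log\delta=O(a)$ on the boundary of a neck. The manifold $M$ is neither a torus bundle nor a union of two twisted interval bundles, because these are of flat, Nil or Sol type. So a neck is diffeomorphic to $T^2\times[0,1]$. Its cross-sections have diameter $O(a)$, and its two \emph{ends} $\partial_\pm$ move smoothly with speed $O(a)$. At each end $\eta\ge-Ca$. The \emph{data} of an end are its type, together with the conformal class of $G_*$ in case (H) and the class $\pm\varphi$ in case (S). By continuity, the data are constant in time.

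We can follow a neck backwards in time until $\tau=\tau(a)$ or until $\min\delta=\frac a{10}$. In the second case, the whole neck is at that moment described by the $\cosh$-profile. Its ends are then \emph{twins}, by which we mean that both have type (S) with the same $\varphi$. Up to deck transformations, there are only finitely many necks at time $\tau(a)$. So in both cases the length of the initial neck, and $\delta^{-1}$ on it, are bounded in terms of $a$.

\section{Further geometric properties of necks}\label{sec:further}
\begin{Proposition}\label{Prop:neck}
Every blowdown limit with $d=1$ is, in a suitable basis of $\IR^2$, a convex flow with axis $(1,0)$ or $\frac1{\sqrt2}(1,1)$.
\end{Proposition}

\begin{proof}
Let the limit be taken at $(x_i,\tau_i)$. Choose $T_i\to\infty$ so slowly that $\delta\to0$ on the parabolic neighborhoods of size $T_i$. For small $a$, follow the $a$-neck containing $x_i$ backwards from time $\tau_i+T_i$, as above, to a time $\tau_i'$. Then $\tau_i-\tau_i'\to\infty$, because $\partial_\tau\log\delta$ is bounded.

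For two values of $a$ and large $i$, the two necks have the same end data, since Lemma \ref{Lem:ends} describes the regions between their ends. After passing to a subsequence, the ends are twins either for all $i$ or for no $i$. In the latter case the necks go back to time $\tau(a)$, so we may assume that $\Gamma$ and the end data are independent of $i$ and $a$.

Below, $C,c$ are positive constants independent of $a$ and $i$, and $\eps$ denotes quantities that tend to $0$ with $a$, uniformly in $i$. A \emph{controlled} quantity is bounded in terms of $a$, independently of $i$. To \emph{wait} means to increase $\tau_i'$ by a controlled amount. The length of the initial neck then remains controlled.

\medskip\noindent\emph{Step 1. The ends.}
We choose a basis $X_1,X_2$ of $\Gamma\otimes\IR$ as follows. For two ends of type (H), it is orthogonal for both shapes. For ends of different types, $X_2=\varphi$ and $X_1$ is orthogonal to $\varphi$ for the shape of the other end. For two ends of type (S) that are not twins, it consists of the two classes $\varphi$. For twins, $X_2=\varphi$, and $X_1$ is a shortest element, at some point of the initial neck, that completes it to a basis of $\Gamma$. Put
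\[ u_j=\log|X_j|_G,\qquad\vartheta=-\log\sin\angle(X_1,X_2)=u_1+u_2-\log|X_1\wedge X_2|_G . \]
Initially $\vartheta$ and $|X_j|_{\hat G}$ are controlled. Along an end of type (S), $\partial_\tau G$ equals the part of $G$ orthogonal to $\varphi$, up to $O(a)G$. So for $X$ independent of $\varphi$, the number $\kappa=|{\cot\angle(X,\varphi)}|$ satisfies $\partial_\tau\kappa\le-\frac14\kappa+Ca$. After waiting, we therefore have along both ends
\begin{equation}\label{eq:ends}
\vartheta\le Ca,\qquad|X_j|_{\hat G}\le Ca,\qquad\tfrac d{d\tau}u=V_\pm+O(a).
\end{equation}
Here $V_\pm=(\frac12,\frac12)$ for type (H), and $V_\pm$ is $(\frac12,0)$ or $(0,\frac12)$ for type (S). Let $e=V_+/|V_+|$.

\medskip\noindent\emph{Step 2. A barrier.}
For a small fixed $\alpha>0$, let $\beta=|X_1|_{\hat G}^\alpha+|X_2|_{\hat G}^\alpha$. Then $\delta\le C\beta$ and $|\nabla\beta|\le C\beta$. Since $\log|X_j|_{\hat G}=u_j-\frac\tau2$ has bounded derivatives, \eqref{eq:approx} gives
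\[ -\tfrac12\beta\le\Box\beta\le-\tfrac\alpha4\beta . \]
By \eqref{eq:ends} and the maximum principle, $\beta\le Ca^\alpha$ after waiting. For a large constant $C_1$, the functions $u_j+C_1\beta$ and $\vartheta+C_1\beta$ are subsolutions of the heat equation, and the functions $u_j-\vartheta-C_1\beta$ are supersolutions. Moreover $\Box(\eta+C_1\beta)\ge-(\eta+C_1\beta)$, and $\eta+C_1\beta\ge0$ at the ends. Hence
\begin{equation}\label{eq:etalower}
\eta\ge-C_1\beta-Ce^{\tau_i'-\tau}.
\end{equation}

\medskip\noindent\emph{Step 3. Initial values are forgotten.}
Let $\psi$ solve $\Box\psi=0$, with value $1$ on the initial neck and value $0$ at the ends. We claim that $\sup\psi\to0$ as $\tau-\tau_i'\to\infty$, uniformly in $i$.

Let $W=1+C_2\beta$, where $C_2$ is large and $a$ is so small that $W\le2$. Then
\begin{align*}
\Box(\psi^2W)&\le-W|\nabla\psi|^2+\psi^2\big(\Box W+4|\nabla W|^2\big)\\
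&\le-|\nabla\psi|^2-\psi^2\big(\tfrac\alpha4C_2\beta-CC_2^2\beta^2\big).
\end{align*}
For large $C_2$ and small $a$, the last term absorbs the terms of order $\beta$ coming from \eqref{eq:measure} and \eqref{eq:etalower}. So
\[ \frac d{d\tau}\int\psi^2W\,dm\le-\int|\nabla\psi|^2dm+Ce^{\tau_i'-\tau}\int\psi^2W\,dm . \]
Thus $\int\psi^2dm$ and $\iint|\nabla\psi|^2dm\,d\tau$ are controlled. On any long time interval, there is therefore a time at which $\int|\nabla\psi|^2dm$ is small. After time $\tau_i'+1$, the Hessian of $\psi$ is bounded, by parabolic estimates on the universal cover. Balls of radius $r\le1$ have $m$-measure at least $cr^3$. So $\sup|\nabla\psi|$ is small at that time. As $\psi$ vanishes at the ends and $\int\psi^2dm$ is controlled, $\sup\psi$ is small as well. It is nonincreasing, which proves the claim.

Comparing $\vartheta+C_1\beta$ with $\eps$ plus a controlled multiple of $\psi$, we get $\vartheta\le\eps$ after waiting. Let $P_\tau$ be the parabolic boundary of the part of the neck after time $\tau$. Let $\td u$ solve the heat equation there, with $\td u=u$ on $P_\tau$. The sub- and supersolutions of Step 2 now show that for every $\tau$
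\begin{equation}\label{eq:caloric}
|u-\td u|\le\eps .
\end{equation}

\medskip\noindent\emph{Step 4. Quasiconvexity.}
On each time slice, let
\[ \zeta=\frac{\dist(\cdot,\partial_-)}{\dist(\cdot,\partial_-)+\dist(\cdot,\partial_+)} . \]
Its level sets have diameter $O(a)$. The map $(\zeta,\tau)$ projects the neck onto a rectangle. We order $P_\tau$ by going down the left side, along the bottom, and up the right side.

Fix $\nu$ with $\ip\nu{V_+}>0$ and $\ip\nu{V_-}\ne0$; in this step constants may depend on $\nu$. Let $w=\ip u\nu$, and let $\omega(\tau)$ be the defect of $w$ on $P_\tau$. By \eqref{eq:ends}, $w$ increases in time along $\partial_+$ and is monotone along $\partial_-$, both at a definite rate. So $\omega(\tau_i')$ is controlled. We claim that after a controlled time
\begin{equation}\label{eq:defect}
\omega(\tau)\le(\omega(\tau_i')-1)_++\eps .
\end{equation}
Iterating this a controlled number of times, we get $\omega\le\eps$ after waiting.

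Up to $O(a)$, the restriction of $w$ to $P=P_{\tau_i'}$ is a Lipschitz function of one variable $s$, namely length on the bottom and time on the sides. Its quasiconvex envelope is
\[ \bar w(s)=\max\Big\{\min_{s'\le s}w(s'),\ \min_{s'\ge s}w(s')\Big\}. \]
Let $v$ solve the heat equation with boundary values $\max\{\bar w,w-1\}$. These boundary values are Lipschitz, have defect at most $(\omega(\tau_i')-1)_++\eps$, and differ from $w$ by at most $1+\eps$. Along the ends they agree with $w$, up to $O(a)$, after a controlled time. By \eqref{eq:caloric} and Step 3, we have $|v-w|\le2$ everywhere and $|v-w|\le\eps$ after a controlled time. The first bound and the H\"older estimates up to the boundary, applied on the universal cover, show that $v$ oscillates by at most some $\eps_1=\eps$ on each level set of $(\zeta,\tau)$.

Now take points $y_1,y_2,y_3\in P_\tau$, in this order, with $v(y_2)>\max\{v(y_1),v(y_3)\}+3\eps_1$. By the maximum principle, $y_2$ can be joined to $P$ by a path on which $v>v(y_2)-\eps_1$. Likewise $y_j$, $j=1,3$, can be joined to $P$ by a path on which $v<v(y_j)+\eps_1$. For a point on an end we take the constant path, and the other paths run through times at most $\tau$. In the rectangle, the middle path is disjoint from the other two, and it separates them. So the three endpoints on $P$ occur in the same order. Hence the defect of $v$ on $P_\tau$ exceeds its defect on $P$ by at most $3\eps_1$. This proves \eqref{eq:defect}.

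\medskip\noindent\emph{Step 5. There are no long flat regions.}
For two points of the neck, let $\osc(x,y)$ be the oscillation of $u$ on the part between them. For a large constant $C_3$, put
\[ \Lambda(\tau)=\sup_{x,y}\big(\dist_\tau(x,y)-C_3\osc_\tau(x,y)\big). \]
Suppose that the expression in brackets is at least $C_3$ for some pair $x,y$. Move these points by a bounded amount so that they stay in the neck during $[\tau-1,\tau]$. Throughout this interval we then have $\osc(x,y)\le CC_3^{-1}\dist(x,y)$.

Cut a minimizing geodesic from $x$ to $y$ into segments of length about $\sqrt\eps$, where we may assume $\eps\ge a$. Let $w$ be as in Step 4. On each segment, $\int|\nabla w|$ exceeds the absolute increment of $w$ by at most $C\eps$. Since $w$ has defect at most $\eps$, the absolute increments add up to at most $C\osc(x,y)$ plus $C\eps$ per segment. Using two independent $\nu$, we see that the average of $|\nabla u|$ along the geodesic is at most $C(C_3^{-1}+\sqrt\eps)$. Also $\vartheta\le\eps$. By interpolation and the curvature formula in section \ref{sec:invariant}, the average of $|{\Ric_{\hat g}}|$ is then at most $\frac14$, if $C_3$ is large and $a$ is small. So $\partial_\tau\log\dist(x,y)\le-\frac14$ on $[\tau-1,\tau]$. It follows that
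\[ \Lambda(\tau)\le\tfrac45\Lambda(\tau-1)+CC_3 , \]
and this also holds if no such pair exists. After waiting, we have $\Lambda\le CC_3$.

\medskip
Finally, let $i\to\infty$ and then $a\to0$. Normalized at the base point, $X_1$ and $X_2$ subconverge to Killing fields of the blowdown limit. By Step 3 they are orthogonal everywhere, so the limit is diagonal. Step 4 gives property (i) of Definition \ref{Def:convex} for a dense set of $\nu$, and hence for all of them. Step 5 gives (ii). If $e=(0,1)$, we interchange $X_1$ and $X_2$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}
\begin{proof}[Proof of Theorem \ref{Thm:limits}]
Passing to a component and to a double cover, we may assume that $M$ is connected and orientable. For the flat, Nil and Sol types, we apply Proposition \ref{Prop:Lott}. Otherwise limits exist by Lemma \ref{Lem:limits}. The case $d=3$ is part (a) of that lemma, the case $d=2$ is Proposition \ref{Prop:circle}, and the case $d=1$ follows from Propositions \ref{Prop:neck} and \ref{Prop:convex}.
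\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:examples}(a)]
By Proposition \ref{Prop:Bamler}(iii), for every small $a$ the two cusps are joined at all late times by an $a$-neck with ends of type (H). We use the notation of section \ref{sec:further}; the basis $X_1,X_2$ does not depend on $a$. Put $w=\ip ue$ and $v=\ip u{e^\perp}=(u_1-u_2)/\sqrt2$. At the ends, $v=v_\pm+O(a)$ for constants with $|v_+-v_-|=D/\sqrt2$. By Step 3 and \eqref{eq:caloric}, $v$ eventually lies between $v_-$ and $v_+$, up to $\eps$.

Consider points where $w(\cdot,\tau)$ attains its minimum $w_0(\tau)$. They are not at the ends or in the hyperbolic pieces, where $w$ increases towards the thick part. So $\delta\to0$ at these points. In a blowdown limit based at them, $v$ is bounded and $w$ has a critical point. This excludes the $\cS_p$, so the limit is some $\BB_{k,e}$. The oscillation of $v$ on it is
\begin{equation}\label{eq:width}
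\int_\IR\sqrt{\tfrac{1-k^2}2}\,\sech\Big(\frac{k\sigma}{\sqrt2}\Big)d\sigma=\frac{\pi\sqrt{1-k^2}}k\le\frac D{\sqrt2}.
\end{equation}
At the base point $\partial_\tau w=k/2$. So $\partial_\tau w_0\ge c>0$ for almost all large $\tau$, and $\Psi=e^{-\lambda(w-w_0)}$ is a supersolution of the heat equation for a small $\lambda>0$ independent of $a$.

By Step 4, the set $\{w>w_0+1\}$ consists of two separate parts, one on each side of the minimum points. Apply the maximum principle on each part to $\ip{\td u}{e^\perp}-v_\pm$. With Step 3 and \eqref{eq:caloric}, this gives $|v-v_\pm|\le\eps+C\Psi$ for large $\tau$. So in the limit $v$ tends to $v_\pm$ at the two ends, and equality holds in \eqref{eq:width}. This determines $k$ as claimed. At the base point,
\[ \Ric(n,n)=-q_1-q_2-|p|^2=-\frac k{\sqrt2}-\frac{1-k^2}2=-\frac34+\frac12\Big(k-\frac1{\sqrt2}\Big)^2 . \qedhere \]
\end{proof}

In the next example, the circle fibers have different lengths on the two halves of the surface. The collars between the halves degenerate before the lengths can equalize. A similar degeneration of collars is known from the Teichm\"uller harmonic map flow of \cite{RT}.

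\begin{proof}[Proof of Theorem \ref{Thm:examples}(b)]
Let $\Sigma$ be the double of a pair of pants $P$, and let $\iota$ be the reflection in $\partial P$. We consider warped products $th+e^{2u}d\theta^2$ on $\Sigma\times S^1$, starting at $t=1$. The flow exists for all time by \cite[Theorem 1.1(ii)]{LS}. By \eqref{eq:circle} it is equivalent to
\[ \partial_\tau h=-(2K+1)h+2\,du\otimes du,\qquad\partial_\tau u=\Delta u . \]
This system preserves the symmetry $\iota^*h=h$, $\iota^*u=-u$, and the bound $|u|\le1$. It also preserves $2K+1\ge|\nabla u|^2$, by \cite[(2.16)]{LS}.

Let $h_0$ denote the metric of curvature $-\frac12$ conformal to $h$. It has area $8\pi$, and $\partial P$ is geodesic for it. Let $\ell$ be the $h_0$-length of $\partial P$, and let $\bar u$ be the $h_0$-average of $u$ on $P$. Set
\begin{gather*}
E=\int|\nabla u|^2dA,\qquad B=\int(2K+1)\,dA=\area h-8\pi,\\
Q=\int\big(|\nabla u|^4+2(\Delta u)^2\big)dA .
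\end{gather*}
As in \eqref{eq:AI}, we have $\partial_\tau E=-Q$ and $\partial_\tau B=E-B$.

Fix a small $\eps>0$. Choose the initial $h_0$ to be $\iota$-invariant with $\ell$ very small. Its collars then have large modulus, so there is an odd function $u$ with $0\le u\le1$ on $P$, $E\le\eps$ and $\int u^2dA_0\ge8\pi-\eps$. Let $h=e^{2w}h_0$, where $w$ is the unique solution of $-2\Delta_0w+e^{2w}=1+|\nabla u|_0^2$. Then $2K+1=|\nabla u|^2$ initially. So $E\le B\le\eps$ at all times. Since $K\ge-\frac12$, the maximum principle for the conformal factor gives $h\ge h_0$. Thus $dA-dA_0$ is a nonnegative measure of mass $B$.

Consider the maximal time interval on which $\ell\le1$ and $\bar u\ge\frac12$. Hyperbolic pairs of pants with $\ell\le1$ satisfy a uniform Poincar\'e inequality, because they consist of a connected part of bounded geometry and three half-collars that widen exponentially towards it. Hence
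\[ \int_P(u-\bar u)^2dA_0\le CE,\qquad\int_P(u-\bar u)^2dA\le CB . \]
Let $N\subset P$ be the $h_0$-neighborhood of $\partial P$ of width $1$. As $u=0$ on $\partial P$, the trace inequality on $N$ gives $\bar u^2\ell\le CE$. So $\ell\le CE$ and $\area_hN\le C\ell+B\le CB$. By Cauchy--Schwarz, the energy $E_N$ of $u$ on $N$ is at most $C\sqrt{BQ}$. With $\chi=\min\{1,\dist_{h_0}(\cdot,\partial P)\}$ we obtain
\begin{align*}
\tfrac12E-E_N&\le\int_P\chi|\nabla u|^2dA\\
&=-\int_P\chi(u-\bar u)\Delta u\,dA-\int_N(u-\bar u)\ip{\nabla\chi}{\nabla u}_0\,dA_0\\
&\le C\sqrt{BQ}+C\sqrt{EE_N}.
\end{align*}
Therefore $E^2\le CBQ$. Distinguishing the cases $E\ge\frac12B$ and $E\le\frac12B$, we get
\[ \partial_\tau(E+B)=-Q-(B-E)\le-c(E+B). \]
So $E+B\le2\eps e^{-c\tau}$ and $\ell\le C\eps e^{-c\tau}$. Moreover
\[ \partial_\tau\int u^2dA=-2E-\int u^2\big(2K+1-|\nabla u|^2\big)dA\ge-(E+B). \]
Hence $8\pi-C\eps\le\int u^2dA\le8\pi\bar u^2+C\eps$. For small $\eps$, both conditions $\ell\le1$ and $\bar u\ge\frac12$ therefore persist for all time. By the collar lemma, $\diam h\ge\diam h_0\ge c\log(1/\ell)\ge c'\tau$.
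\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
By \cite[Theorem 1.1]{Bam2}, the flow is eventually smooth or empty. By Theorem \ref{Thm:limits}, it suffices to check the bounds on the solitons at time $1$. The Nil soliton has sectional curvatures in $[-\frac14,\frac1{12}]$ and Ricci eigenvalues $-\frac16,-\frac16,\frac16$.

On $\cS_p$ and $\BB_{k,e}$, the eigenvalues of the curvature operator are $K_j=-q_j-p_j^2$ for $j=1,2$, and $K_{12}=-p_1p_2$. The Ricci eigenvalues are their pairwise sums. Since $|p|^2\le\frac12$, we have $|K_{12}|\le\frac14$. Inequality \eqref{eq:Harnack} for the vectors $(1,0)$ and $(\frac12,\frac12)$ gives
\[ K_1\ge-\tfrac12+\tfrac12p_2^2,\qquad K_1+K_{12}\ge-\tfrac12-\tfrac12p_1^2\ge-\tfrac34,\qquad K_1+K_2\ge-\tfrac34 . \]
For the upper bounds we use \eqref{eq:solitoneq}, which holds with $b=0$ or $b=ke$. In either case $|b|\le1$ and $b_1,b_2\ge0$. So
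\begin{align*}
K_1&=-\tfrac12b_1+\ip pb\,p_1-p_1^2\le\tfrac14\ip pb^2\le\tfrac18,\\
K_1+K_{12}&=-b_1(\tfrac12-p_1^2)-p_1^2-(1-b_2)p_1p_2\le\tfrac14p_2^2\le\tfrac18,\\
K_1+K_2&=-\textstyle\sum_jb_j(\tfrac12-p_j^2)+(b_1+b_2)p_1p_2-|p|^2\le0 .
\end{align*}
The same estimates hold with the indices interchanged. This proves the four bounds.

The constants $-\frac12$, $\frac14$ and $\frac16$ are attained asymptotically by the locally homogeneous flows on compact quotients of $\IH^2\times\IR$, Sol and Nil. For the constant $-\frac34$, we use that the cusp shapes of orientable finite volume hyperbolic $3$-manifolds are dense in the Teichm\"uller space of the torus (\cite{Nim}, see also \cite{DP}). Choose such a manifold with a marked cusp shape $\zeta$ in the upper half-plane for which $\dist(\zeta,\zeta+1)$ is close to $\sqrt2\pi$. Double it along its boundary, inserting a Dehn twist at this cusp. The result is closed and aspherical, so it carries a long-time existent Ricci flow \cite[Corollary 1.3]{Bam2}. Theorem \ref{Thm:examples}(a) applies to this flow with $k$ as close to $1/\sqrt2$ as we wish.
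\end{proof}

\begin{thebibliography}{Bam2}
\bibitem[Bam1]{Bam1} R. Bamler, \emph{Long-time analysis of 3 dimensional Ricci flow I}, arXiv preprint (2011).
\bibitem[Bam2]{Bam2} R. Bamler, \emph{Long-time behavior of 3-dimensional Ricci flow}, Introduction and parts A--D, Geom. Topol. 22 (2018). Numbers refer to the Introduction, arXiv:1411.6658.
\bibitem[CFG]{CFG} J. Cheeger, K. Fukaya, M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992).
\bibitem[DP]{DP} V. Dang, J. Purcell, \emph{Cusp shape and tunnel number}, Proc. Amer. Math. Soc. 147 (2019).
\bibitem[FIN]{FIN} M. Feldman, T. Ilmanen, L. Ni, \emph{Entropy and reduced distance for Ricci expanders}, J. Geom. Anal. 15 (2005).
\bibitem[Fuk]{Fuk} K. Fukaya, \emph{A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters}, J. Differential Geom. 28 (1988).
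\bibitem[Ham]{Ham} R. Hamilton, \emph{Non-singular solutions of the Ricci flow on three-manifolds}, Comm. Anal. Geom. 7 (1999).
\bibitem[Lis]{Lis} B. List, \emph{Evolution of an extended Ricci flow system}, Comm. Anal. Geom. 16 (2008).
\bibitem[Lot1]{Lot1} J. Lott, \emph{Dimensional reduction and the long-time behavior of Ricci flow}, Comment. Math. Helv. 85 (2010).
\bibitem[Lot2]{Lot2} J. Lott, \emph{Under Ricci flow, a 3-torus goes flat}, arXiv:2608.30027.
\bibitem[LS]{LS} J. Lott, N. Sesum, \emph{Ricci flow on three-dimensional manifolds with symmetry}, Comment. Math. Helv. 89 (2014). Numbers refer to arXiv:1102.4384.
\bibitem[Nim]{Nim} B. Nimershiem, \emph{Isometry classes of flat 2-tori appearing as cusps of hyperbolic 3-manifolds are dense in the moduli space of the torus}, in: Low-dimensional topology (Knoxville, 1992), International Press, 1994.
\bibitem[Per1]{Per1} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
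\bibitem[Per2]{Per2} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.
\bibitem[Ram]{Ram} D. Ramos, \emph{An asymptotically cusped three dimensional expanding gradient Ricci soliton}, arXiv:1211.4513.
\bibitem[RT]{RT} M. Rupflin, P. Topping, \emph{Flowing maps to minimal surfaces}, Amer. J. Math. 138 (2016).
\bibitem[Str]{Str} J. Streets, \emph{Scalar curvature, entropy, and generalized Ricci flow}, Int. Math. Res. Not. (2023).
\end{thebibliography}

\end{document}
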